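\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fk}{\mathfrak}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\ovl}{\overline}
\newcommand{\wht}{\widehat}
\newcommand{\wti}{\widetilde}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\WF}{\operatorname{WF}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
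\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Characters and isotropy representations]{Characters and isotropy
representations for real groups and their nonlinear covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the character of a representation with the vector bundles on
nilpotent orbits that govern its $K$-structure. The group is any
connected semisimple Lie group with finite center, linear or not. Near
an elliptic element $\ga$, the largest nilpotent orbits enter the
asymptotic expansion of the character with coefficients given by a
Lefschetz formula: the trace of $\ga$ on Vogan's isotropy
representation, divided by a determinant on the cotangent space of the
orbit. For $\ga=1$ this is the Barbasch--Vogan conjecture that the wave
front cycle equals the associated cycle. Schmid and Vilonen proved it
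for linear groups; we obtain it for all finite covers, by a short
argument with $K$-types.
\end{abstract}

\maketitle

\section{Introduction}

Let $G_0$ be a connected real semisimple Lie group with finite center,
not necessarily linear, and let $K_0$ be a maximal compact subgroup.
Write $\fk g_0=\fk k_0+\fk s_0$ for the Cartan decomposition, and
$\fk g,\fk k,\fk s,K$ for the complexifications. A bar denotes
conjugation with respect to $\fk g_0$. The Killing form $B$ identifies
$\fk g^*$ with $\fk g$, and $(\fk g/\fk k)^*$ with $\fk s$. Fix a complex
nilpotent orbit $\calO_c\subset\fk g$, of dimension $2d$.

\begin{definition}
A $(\fk g,K)$-module $\Xi$ of finite length is bounded by $\calO_c$ if
the annihilator of each composition factor has associated variety
contained in $\ovl{\calO_c}$.
\end{definition}

For irreducible $\Xi$ one takes $\calO_c$ to be the dense orbit in the
associated variety of the annihilator. The components of the associated
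variety of $\Xi$ are then closures of $K$-orbits in $\calO_c\cap\fk s$
\cite[Theorem 8.4]{V}.

Call an $\fk{sl}(2)$-triple $\{e,h,f\}$ \emph{normal} if
$h\in i\fk k_0$, $e\in\fk s$ and $f=\bar e$. Every $K$-orbit
$\calO\subset\calO_c\cap\fk s$ has the form $K\cdot f$ for a normal
triple. Put
$$
\xi=h+e-f\in i\fk g_0,\qquad \calO_\bbR=G_0\cdot\xi .
$$
The map $\calO\mapsto\calO_\bbR$ is the Kostant--Sekiguchi bijection onto
the $G_0$-orbits in $\calO_c\cap i\fk g_0$ \cite{Se}. Let $C$ be the
centralizer of the triple in $K$. It is a Levi factor of $C_K(f)$, with
maximal compact subgroup $C_0=C\cap K_0$.

There are two ways of attaching these orbits to $\Xi$. The first is
algebraic. Let $M$ be a finitely generated $(S(\fk s),K)$-module
supported in $\ovl{\calO_c}\cap\fk s$. Filter $M$ so that the quotients
are sheaves on this reduced variety, and add their fibers at $f$. The
result is a representation $\psi_\calO(M)$ of $C$. For $M=\gr\Xi$ it is
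independent of all choices \cite[Theorem 2.13]{V}. We call it the
\emph{isotropy representation} $\psi_\calO(\Xi)$. The \emph{associated
cycle} is $\sum_\calO\dim\psi_\calO(\Xi)\,[\calO]$.

The second is analytic \cite{BV}. Let $\Theta$ be the character of
$\Xi$, let $\ga\in K_0$, and let $\fk z_0$ be the centralizer of $\ga$
in $\fk g_0$. As $t\downarrow0$ there is an expansion
\begin{equation}\label{eq:exp}
\Theta(\ga\exp tX)\sim\sum_k t^kD_k^\ga(X),\qquad X\in\fk z_0 .
\end{equation}
Each $D_k^\ga$ is the Fourier transform of an invariant distribution
$\check D_k^\ga$ supported on nilpotent elements of $i\fk z_0$. Our
convention is $\wht m(X)=\langle m,e^{B(\cdot,X)}\rangle$. An orbit
$\Omega$ of dimension $2\delta$, with Kirillov--Kostant form $\sigma$,
carries the measure
$\nu_\Omega=|\sigma^\delta|/((2\pi)^\delta\delta!)$. For $\ga=1$ the
leading term of \eqref{eq:exp} is a combination of the
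$\wht\nu_{\calO_\bbR}$, and its coefficients form the \emph{wave front
cycle}.

Our main result computes the analytic invariants from the algebraic
ones. Write $\det'$ for the product of the nonzero eigenvalues.

\begin{theorem}\label{t:main}
Let $\Xi$ be bounded by $\calO_c$. Let
$\calO=K\cdot f\subset\calO_c\cap\fk s$ and $\ga\in C_0$. Let
$\Omega$ be the orbit of $\xi$ under the connected centralizer of $\ga$
in $G_0$, and put $2\delta=\dim\Omega$. On a neighborhood of $\Omega$
one has $\check D_k^\ga=0$ for $k<-\delta$, and
$$
\check D_{-\delta}^\ga=
\frac{\tr\big(\ga\mid\psi_\calO(\Xi)\big)}
{\det'\big(1-\ga\mid T_f^*\calO\big)}\ \nu_\Omega .
$$
\end{theorem}

By the Kostant--Sekiguchi correspondence for $\fk z_0$, every orbit in
$\calO_c\cap i\fk z_0$ comes from a normal triple fixed by $\ga$. So the
theorem gives the coefficients of all these orbits at all elliptic
elements. Conversely it recovers the isotropy representations from the
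character. The case $\ga=1$ is the conjecture of Barbasch and Vogan.

\begin{theorem}\label{t:bv}
Let $\Xi$ be bounded by $\calO_c$. Then
$$
\Theta(\exp tX)=t^{-d}\sum_{\calO\subset\calO_c\cap\fk s}
\dim\psi_\calO(\Xi)\ \wht\nu_{\calO_\bbR}(X)+O(t^{1-d}).
$$
Thus the wave front cycle of an irreducible representation equals its
associated cycle, whether or not $G_0$ is linear.
\end{theorem}

The statement about cycles extends to reductive groups in
Harish-Chandra's class, by restriction to the connected derived
subgroup.

For a finite-dimensional algebraic representation $\psi$ of $C_K(f)$,
let $R(\calO,\psi)$ be the space of regular sections of the equivariant
bundle on $\calO$ with fiber $\psi$. The orbit philosophy predicts that
unipotent representations have such a $K$-structure
\cite[Conjecture 12.1]{V}. Barbasch and Tsai \cite{BT} verified this for
a family of genuine representations of the nonlinear groups
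$\wti{Spin}(a,b)$. Davis and Mason-Brown \cite{DM} proved it, together
with unitarity, for their small-boundary unipotent representations,
nonlinear groups included. The philosophy also predicts that the
character is governed by the real orbit. We show that the first
prediction implies the second to leading order.

\begin{cor}\label{c:unip}
Let $\Xi$ be bounded by $\calO_c$. Suppose that
$\Xi|_K\cong R(\calO,\psi)$, where $\calO\subset\calO_c\cap\fk s$ has
boundary of codimension at least two. Then Theorem \ref{t:main} holds
with $\psi_\calO(\Xi)=\psi|_C$, and with $\psi_{\calO'}(\Xi)=0$ for
$\calO'\neq\calO$. In particular
$$
\Theta(\exp tX)=t^{-d}\dim\psi\cdot\wht\nu_{\calO_\bbR}(X)+O(t^{1-d}).
$$
\end{cor}

For linear groups Theorem \ref{t:bv} is due to Schmid and Vilonen
\cite{SV}, after Chang \cite{Ch} had treated complex groups. Their proof
uses characteristic cycles on the flag variety and the Matsuki
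correspondence for sheaves. We know of no proof in the literature for
nonlinear groups, and of no general result like Theorem \ref{t:main}
for noncentral $\ga$, even for linear groups. The shape of the formula
is that of the character formulas of Duflo, Heckman and Vergne
\cite{DHV} for discrete series.

Our proof uses neither the flag variety nor \cite{SV}. We multiply the
Weyl numerator of $\Xi|_K$ by an explicit polynomial, and examine the
product in the direction of $h$. We compute it once from $\gr\Xi$ and
once from $\Theta$. On each side only one orbit survives. The reason is
an inequality from the theory of Kirwan and Ness \cite{Ki,Ne}. The idea
of comparing the two cycles through the asymptotics of $K$-types goes
back to Vogan; see Vergne \cite{Ve}. The generators of equivariant
$K$-theory used below appear in \cite{AV}, and the localization uses the
equivariant forms of Berline and Vergne \cite{BGV}.

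The paper is arranged as follows. Section 2 contains the facts we need
about nilpotent orbits and asymptotic expansions. Section 3 is the
algebraic computation. Section 4 relates the expansion \eqref{eq:exp} to
the $K$-character, and Section 5 localizes its terms. In Section 6 we
match the two computations and give examples.

\section{Preliminaries}

If $\calO_c=0$ then $\Xi$ is finite-dimensional and there is nothing to
prove, so we assume $h\ne0$. Let $\theta$ be the Cartan involution and
$X^*=-\theta\bar X$. Then $\langle X,Y\rangle=B(X,Y^*)$ is a positive
Hermitian form on $\fk g$. We write $\fk g[j]$, $\fk k[j]$, $\fk s[j]$
for the $j$-eigenspaces of $\ad h$, and $\fk s[\ge2]$ and so on for their
sums. Let $L$ and $L_0$ be the centralizers of $h$ in $K$ and $K_0$.
They are connected.

Fix $\ga\in C_0$, and a maximal torus $T_0$ of $L_0$ containing $\ga$.
Weights are regarded as elements of $i\fk t_0$. Choose positive roots
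for $K$ so that $h$ is dominant. For a $T_0$-module $U$, let $\Delta(U)$
be its set of weights with multiplicity. A superscript $\ga$ denotes
fixed points, so that $\fk z=\fk g^\ga$. Put
$$
\calC=\ovl{\calO_c}\cap i\fk z_0 .
$$
For $\eta=\eta_{\fk k}+\eta_{\fk s}\in\calC$, the equation
$B(\eta,\eta)=0$ says that
\begin{equation}\label{eq:cone}
|\eta_{\fk k}|=|\eta_{\fk s}| .
\end{equation}
So the projection $p:\calC\to i\fk k_0^\ga$ is proper. The set
$\calO_c\cap i\fk z_0$ is a manifold whose tangent space at $\xi$ is
$[\fk z_0,\xi]$. Hence $\Omega$ is open in $\calC$. By the theory of
$\fk{sl}(2)$,
\begin{equation}\label{eq:dim}
\delta=\dim\fk k^\ga[\ge1]+\dim\fk s^\ga[\ge2].
\end{equation}

\subsection{Nilpotent orbits}

\begin{lemma}\label{l:ness}
Let $\eta\in\ovl{\calO_c}$. There is $y=y^*$ with $|y|=|h|$ such that
$$
\langle[\eta,\eta^*],y\rangle\ge2|\eta|^2,
$$
and equality implies $[y,\eta]=2\eta$. Consequently $|h'|\le|h|$ for
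every normal triple $\{e',h',f'\}$ with $f'\in\ovl{\calO_c}$.
\end{lemma}

\begin{proof}
The variety $\ovl{\calO_c}$ is the saturation of $\fk g[\ge2]$ under the
compact form of the adjoint group. So there is a conjugate $y$ of $h$
under this compact form such that $\eta$ lies in the sum of the
eigenspaces of $\ad y$ with eigenvalues $\ge2$. Now use
$\langle[\eta,\eta^*],y\rangle=\langle[y,\eta],\eta\rangle$. For the last
assertion take $\eta=e'$. Then $[\eta,\eta^*]=h'$ and
$2|\eta|^2=|h'|^2$.
\end{proof}

\begin{lemma}\label{l:core}
Let $\Gamma$ be the set of $\eta\in\calC$ such that $\eta_{\fk k}=h$ and
$\eta_{\fk s}$ has no component in $\fk s[j]$ for $|j|\ge3$. Then
$$
\Gamma=\{h+x-\bar x\ :\ x\in\fk s^\ga[2],\ [x,\bar x]=h\}.
$$
This set is the orbit of $\xi$ under the identity component of
$L_0^\ga$. Its real dimension is $\dim_\bbC\fk s^\ga[2]$.
\end{lemma}

\begin{proof}
Let $\eta\in\Gamma$. Then $\eta^*=h-\eta_{\fk s}$, so
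$[\eta,\eta^*]=-2[h,\eta_{\fk s}]$. By \eqref{eq:cone} and
Lemma \ref{l:ness},
$$
4|h|^2=2|\eta|^2\le\langle[\eta,\eta^*],y\rangle
\le2\,\big|[h,\eta_{\fk s}]\big|\,|h|\le4|h|^2 .
$$
So equality holds throughout. The last equality gives
$\eta_{\fk s}=x-\bar x$ with $x\in\fk s^\ga[2]$. The middle one gives
$y=-(x+\bar x)$. The first gives $[y,\eta]=2\eta$, which reads
$[x,\bar x]=h$. Conversely any such $x$ belongs to a normal triple with
neutral element $h$, so $h+x-\bar x\in\calO_c$.

Each such $x$ satisfies $[\fk l^\ga,x]=\fk s^\ga[2]$. So it lies in the
open orbit of $(L^\ga)^\circ$, and it can be written
$x=\Ad(l\exp Y)e$ with $l\in(L_0^\ga)^\circ$ and $Y\in i\fk l_0^\ga$. Put
$x_r=\Ad(\exp rY)e$. The function $B([x_r,\bar x_r],Y)$ has derivative
$2|[Y,x_r]|^2$, and takes the same value at $r=0$ and $r=1$. Hence
$[Y,e]=0$ and $x=\Ad(l)e$. Finally the centralizer of $e$ in
$\fk l^\ga$ centralizes the triple, so it is stable under conjugation.
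This gives the dimension.
\end{proof}

\subsection{Asymptotic expansions}

Let $u$ be a distribution near $0$ in a real vector space. We write
$u\sim\sum_{k\ge k_0}u_k$ if each $u_k$ is homogeneous of degree $k$ and
$u(tX)-\sum_{k<N}t^ku_k(X)=O(t^N)$ as a distribution, for every $N$.
Such expansions may be multiplied by smooth functions. The $u_k$ are
tempered, and $\check u_k$ denotes the inverse Fourier transform. Wave
front sets are taken with the same sign convention. The next two lemmas
are essentially in \cite{BV}.

\begin{lemma}\label{l:wf}
The support of $\check u_k$ is contained in $\WF_0(u)\cup\{0\}$.
\end{lemma}

\begin{proof}
Let $\la\ne0$ lie outside $\WF_0(u)$. Choose a cutoff $\kappa$, equal to
$1$ near $0$, such that $(\kappa u)^\vee$ decreases rapidly in a conic
neighborhood of $\la$. It is enough to show that the expansion of
$\kappa u$ holds in tempered distributions.

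Put $r=\kappa\cdot(u-\sum_{k<N}u_k)$. The family $t^{-N}r(t\,\cdot)$,
for $t$ in a bounded interval, is equicontinuous. Write a Schwartz
function as $\sum_{j\ge0}\phi_j(2^{-j}\cdot)$, where the $\phi_j$ with
$j>0$ are supported in a fixed annulus. All derivatives of $\phi_j$
decrease faster than any power of $2^{-j}$. The $j$-th term, $j>0$, pairs
to zero with $r(t\,\cdot)$ unless $2^jt$ is bounded. Summing over $j$
gives $r(t\,\cdot)=O(t^N)$ in tempered distributions. The remaining terms
$((1-\kappa)u_k)(t\,\cdot)$ are $O(t^\infty)$.
\end{proof}

\begin{lemma}\label{l:hom}
Let $u$ be an invariant distribution on $\fk z_0$, homogeneous of degree
$k$. Let $\Omega'\subset i\fk z_0$ be a nilpotent orbit of dimension
$2\delta'$. Suppose that, near $\Omega'$, the support of $\check u$ lies
in $\Omega'$. Then near $\Omega'$ one has $\check u=0$ if $k<-\delta'$,
and $\check u$ is a multiple of $\nu_{\Omega'}$ if $k=-\delta'$.
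\end{lemma}

\begin{proof}
Complete $\eta\in\Omega'$ to an $\fk{sl}(2)$-triple with neutral element
$H\in\fk z_0$, and consider the Slodowy slice through $\eta$. It is
transverse to the orbits, so $\check u$ is determined near $\Omega'$ by
its restriction to the slice. This restriction is a combination of
derivatives of the Dirac mass at $\eta$.

The maps $t\Ad(t^{-H/2})$ fix $\eta$. They act on the slice with weights
$1+n_i/2$, where the $n_i$ are the highest weights of $\fk{sl}(2)$ on
$\fk z$. These weights are positive and have sum $\dim\fk z-\delta'$. The
generalized function $\check u$ has degree $-k-\dim\fk z$. So a
derivative of total weight $w\ge0$ can occur only if $k=w-\delta'$.
\end{proof}

\section{Regular Sections}

Let $M$ be a finitely generated $(S(\fk s),K)$-module supported in
$\ovl{\calO_c}\cap\fk s$. Its $K$-multiplicities $m(\mu)$ are finite and
of polynomial growth. Let $W$ and $\rho$ be the Weyl group and the half
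sum of the positive roots of $K$. The \emph{Weyl numerator} of $M$ is the
distribution on $T_0$ given by
$$
N(M)=\sum_\mu m(\mu)\sum_{w\in W}\sgn(w)\,e^{w(\mu+\rho)-\rho}.
$$
It depends only on the $K$-structure, and it is additive in $M$. Put
$$
E=\prod_{\beta\in\Delta(\fk s[\ge3])}(1-e^\beta),\qquad
\Delta_L=\prod_{\al\in\Delta^+(\fk l)}(1-e^{-\al}).
$$
Below, $(1-e^\beta)^{-1}$ always means $\sum_{n\ge0}e^{n\beta}$.

\begin{prop}\label{p:alg}
There is a virtual representation $\tau$ of $L$ with
$\tau|_C=\psi_\calO(M)$ that has the following property. Put
$$
\mathcal B=\Delta_L\cdot\ch\tau\cdot
\prod_{\beta\in\Delta(\fk s[2])}(1-e^\beta)^{-1}.
$$
Then the exponents occurring in $E\,N(M)-\mathcal B$ lie within bounded
distance of a closed cone that does not contain $h$. In particular the
wave front set of $E\,N(M)-\mathcal B$ avoids the direction $h$.
\end{prop}

\begin{proof}
\noindent\textit{Step 1.}
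Let $Q\subset K$ be the parabolic subgroup with Lie algebra
$\fk k[\le0]$. The map
\begin{equation}\label{eq:res}
\pi:Y=K\times_Q\fk s[\le-2]\longrightarrow\ovl\calO
\end{equation}
is proper, and is an isomorphism over $\calO$. A representation $\tau$ of
$L$ defines a vector bundle on $Y$. Its derived direct image defines a
class $F(\calO,\tau)$ in the Grothendieck group of $K$-equivariant
coherent sheaves. The fiber of this class at $f$ is $\tau|_C$.

The orbit $L\cdot f\cong L/C$ is open in the vector space $\fk s[-2]$.
Restriction of equivariant coherent sheaves to an open set is surjective
on Grothendieck groups. So every virtual representation of $C$ is the
restriction of a virtual representation of $L$. The same holds for each
nilpotent $K$-orbit. Induction on the support gives
$$
[M]=\sum_{\calO'\subset\ovl{\calO_c}\cap\fk s}F(\calO',\tau').
$$
Since $\calO$ is open in $\ovl{\calO_c}\cap\fk s$, its coefficient
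$\tau$ restricts to $\psi_\calO(M)$.

Choose the neutral element $h'$ of each $\calO'$ dominant in $i\fk t_0$.
By the Borel--Weil--Bott theorem,
\begin{equation}\label{eq:bott}
N(M)=\sum_{\calO'}\sum_{w\in W}\sgn(w)\,e^{w\rho-\rho}\,w(\ch\tau')
\prod_{\substack{\beta\in\Delta(\fk s)\\ \beta(wh')\ge2}}
(1-e^\beta)^{-1}.
\end{equation}

\medskip
\noindent\textit{Step 2.}
Multiply a term of \eqref{eq:bott} by $E$. The factors with
$\beta(h)\ge3$ cancel. So the exponents of the product lie within
bounded distance of the cone generated by the weights $\beta$ with
$$
\beta(h)\le2\le\beta(wh').
$$
Suppose this cone contains $h$, say $h=\sum t_\beta\beta$ with
$t_\beta\ge0$. By Lemma \ref{l:ness},
$$
|h|^2=\sum t_\beta\,\beta(h)\le\sum t_\beta\,\beta(wh')=B(h,wh')\le|h|^2 .
$$
Hence $wh'=h$. A nilpotent $K$-orbit is determined by its neutral
element, so $\calO'=\calO$ and $w$ is in the Weyl group of $L$. These
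remaining terms add up to $\mathcal B$, by the Weyl denominator formula
for $L$.
\end{proof}

\section{Characters}

Let $\Xi$ be bounded by $\calO_c$. Put $\Theta_\ga(X)=\Theta(\ga\exp X)$
for small $X\in\fk z_0$, and let $\Theta_K$ be the character of
$\Xi|_{K_0}$, a distribution on $K_0$. Both propositions of this section
are additive in $\Xi$, so in the proofs we take $\Xi$ irreducible.

We use the following results of Harish-Chandra \cite{HC1,HC2}, which do
not require linearity. Let $\Box$ be the constant coefficient operator on
$\fk z_0$ defined by $B$. There is an invariant analytic function $J$
with $J(0)\ne0$ such that $\vartheta=J\Theta_\ga$ is locally integrable
near $0$, and $\Box\vartheta=c\vartheta$ for a constant $c$. On each
component of the regular set of a Cartan subalgebra, the product of
$\vartheta$ with the positive roots is an exponential polynomial. The
reciprocal of the absolute value of the product of the positive roots
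defines a locally integrable function on $\fk z_0$.

\begin{prop}\label{p:exp}
There is an expansion $\Theta_\ga\sim\sum D_k^\ga$ in which each
$\check D_k^\ga$ is invariant and supported in $\calC$.
\end{prop}

\begin{proof}
Expand the exponential polynomials in Taylor series. This gives an
expansion $\vartheta\sim\sum\vartheta_k$ with invariant terms, and the
remainders are $O(t^N)$ in $L^1_{\rm loc}$. Divide by $J$.

The distribution $\Theta$ is killed by the annihilator of $\Xi$ and by
the vector fields of conjugation. So $\WF_\ga(\Theta)\subset\calC$, by
\cite[Theorem 8.3.1]{Ho}. By \cite[Theorem 8.2.4]{Ho} the same is true of
$\WF_0(\Theta_\ga)$. Now apply Lemma \ref{l:wf}.
\end{proof}

\begin{prop}\label{p:restrict}
On $\fk k_0^\ga$ one has
$\Theta_K(\ga\exp X)\sim\sum_k\wht{p_*\check D_k^\ga}(X)$.
\end{prop}

\begin{proof}
\noindent\textit{Step 1.}
By \eqref{eq:cone}, no nonzero element of $\calC$ vanishes on
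$\fk k_0^\ga$. Likewise no covector in $\WF(\Theta)$ is conormal to
$K_0$. So $\Theta$ can be pulled back to $K_0$, and to a neighborhood of
$0$ in $\fk k_0^\ga$.

The first pullback is $\Theta_K$. Indeed, let $\pi$ be a Hilbert space
representation with module $\Xi$, and let $\phi\in C^\infty(K_0)$. Then
$\pi(\phi)$ is of trace class. The function
$\tr(\pi(\phi)\pi(\exp Y))$ of $Y\in\fk s_0$ is continuous, and it is the
integral of $\Theta$ against $\phi$ along the slices $K_0\exp Y$. Its
value at $0$ is $\Theta_K(\phi)$. By functoriality of pullback,
$\Theta_K(\ga\exp X)$ is the restriction of $\Theta_\ga$ to
$\fk k_0^\ga$.

\medskip
\noindent\textit{Step 2.}
We check that restriction commutes with the expansion. It is enough to
do this for $\vartheta$. Put
$r_N=\vartheta(t\,\cdot)-\sum_{k<N}t^k\vartheta_k$. The equation
$\Box\vartheta=c\vartheta$ gives $\Box r_N=ct^2r_{N-2}$. Hence
$\Box^jr_N=O(t^N)$ in $L^1_{\rm loc}$ for all $j\ge0$.

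Write $\Box=\Delta_{\fk s}-\Delta_{\fk k}$, the difference of the
Laplacians of $\fk s_0^\ga$ and $\fk k_0^\ga$. For
$\phi\in C_c^\infty(\fk k_0^\ga)$ put
$g(Y)=\int r_N(X+Y)\phi(X)\,dX$, with $Y\in\fk s_0^\ga$. Expand
$\Delta_{\fk s}^j=(\Box+\Delta_{\fk k})^j$ and move the powers of
$\Delta_{\fk k}$ onto $\phi$. This shows that $\Delta_{\fk s}^jg=O(t^N)$
in $L^1_{\rm loc}$ for all $j$. By elliptic regularity $g(0)=O(t^N)$, as
required. Finally, $p$ is proper on $\calC$, so the restriction of
$D_k^\ga$ is the Fourier transform of $p_*\check D_k^\ga$.
\end{proof}

\section{Localization}

This section takes place inside $\fk z$, and we drop the superscript
$\ga$. Thus $\fk k,\fk s,\fk l$ stand for
$\fk k^\ga,\fk s^\ga,\fk l^\ga$, and $K_0,L_0$ stand for the identity
components of $K_0^\ga,L_0^\ga$. Put
$$
\varpi_K=\prod_{\al\in\Delta^+(\fk k)}\al,\qquad
\varpi_L=\prod_{\al\in\Delta^+(\fk l)}\al,\qquad
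\varepsilon=\prod_{\beta\in\Delta(\fk s[\ge3])}(-\beta),
$$
$$
S(X)=\lim_{r\downarrow0}\prod_{\beta\in\Delta(\fk s[2])}
\big(-\beta(X-rh)\big)^{-1},\qquad X\in\fk t_0 .
$$
For an invariant smooth function $u$ on $\fk k_0$, let
$A_Ku=\varpi_K\,u|_{\fk t_0}$. By the Weyl integration formula, $A_K$
extends continuously to invariant distributions, and to invariant
tempered distributions. Define $A_L$ in the same way. The goal of this
section is the following.

\begin{prop}\label{p:loc}
Let $\calT$ be an invariant tempered distribution on $i\fk z_0$,
supported in $\calC$. Suppose that $\calT=c\,\nu_\Omega$ near $\Omega$.
Define distributions $P(\calT)$ and $P_0$ on $i\fk t_0$ by
$$
\wht{P(\calT)}=\varepsilon\,A_K\big(\wht{p_*\calT}\big),\qquad
\wht{P_0}=\varpi_L\,S .
$$
Then $P(\calT)=cP_0$ near $h$. Moreover $h$ is in the support of $P_0$.
\end{prop}

\subsection{Equivariant forms}

We need Stokes' theorem for $\calT$, which away from $\Omega$ need not be
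a measure. For a differential form $\omega$ on $i\fk z_0$, define a
function $\Pf(\omega)$ by requiring that on every orbit $\Omega'$, with
its symplectic orientation,
$$
\Pf(\omega)\,\nu_{\Omega'}=\big[\omega\wedge e^{\sigma/2\pi}\big]_{\rm top}.
$$
This function is smooth. For $\omega=g\,dx_1\cdots dx_{2k}$ it is, up to
a constant, $g$ times the Pfaffian of the Poisson brackets
$\{x_i,x_j\}$.

We use the Cartan model of $T_0$-equivariant forms \cite[Chapter 7]{BGV}.
The differential $d_X$ is normalized so that $\sigma/2\pi+B(\cdot,X)$ is
closed on each orbit. Let $\omega=\sum q_i(X)\omega_i$ be an equivariant
form. Assume that $\eta\mapsto\eta_{\fk t}$ is proper on the
intersection of the supports of $\omega$ and $\calT$. For
$\phi\in C_c^\infty(i\fk t_0)$ put
$$
\omega[\phi]=\sum_i(q_i(\partial)\phi)(\eta_{\fk t})\,\omega_i,\qquad
\langle\Lambda_\calT(\omega),\phi\rangle=\langle\calT,\Pf(\omega[\phi])\rangle .
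$$
Here $q(\partial)e^{B(\cdot,X)}=q(X)e^{B(\cdot,X)}$. The same definition
applies to any invariant distribution on $i\fk z_0$, $i\fk k_0$ or
$i\fk l_0$. It is compatible with direct image under Poisson maps. The
next lemma is a form of an identity of Brylinski \cite{Br}.

\begin{lemma}\label{l:stokes}
For such $\omega$ one has $\Lambda_\calT(d_X\omega)=0$.
\end{lemma}

\begin{proof}
We first claim that $\Pf((d_X\omega)[\phi])=\Pf(d(\omega[\phi]))$. Both
sides are differential operators in $\phi$, so we may take
$\phi=e^{B(\cdot,X)}$. The claim then follows on each orbit, because
$\sigma/2\pi+B(\cdot,X)$ is closed and contractions do not contribute in
top degree.

It remains to show that $\calT$ kills
$\Pf(dg\wedge dx_1\cdots dx_{2k-1})$ when $g$ has compact support and the
$x_j$ are linear. Expanding the Pfaffian along the first row writes this
function as
$$
\sum_j\{g,x_j\}P_j=\sum_j\{gP_j,x_j\}-g\sum_j\{P_j,x_j\},
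$$
with polynomials $P_j$ independent of $g$. Take $g$ compactly supported
on one orbit, and integrate over the orbit. By Stokes' theorem the left
side and the first sum on the right give $0$. Hence
$\sum\{P_j,x_j\}$ vanishes on every orbit. Finally $\calT$ kills each
$\{gP_j,x_j\}$, because it is invariant.
\end{proof}

An oriented $T_0$-module without zero weights has a \emph{Thom form}.
This is a closed equivariant form of integral $1$, supported as close to
$0$ as we like \cite[Chapter 7]{BGV}. Its value at $0$ is the Euler
class, and it differs from the Euler class by an exact form. Suppose the
module is symplectic, with moment map $\sum r_j\la_j$, where the
$r_j\ge0$ are squared norms of complex coordinates. Then the symplectic
orientation has Euler class $\prod(-\la_j)$.

Let $U_{\fk l}$ be the orthogonal complement of $i\fk t_0$ in
$i\fk l_0$. Let $U_{\fk k}$ and $U_{\fk s}$ be the intersections with
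$i\fk z_0$ of $\sum_{j\ne0}\fk k[j]$ and $\sum_{|j|\ge3}\fk s[j]$. Orient
these three spaces so that their Euler classes are $\varpi_L$,
$\varpi_K/\varpi_L$ and $\varepsilon$. Pull back Thom forms by the
orthogonal projections, and call them $\Th_{\fk l}$, $\Th_{\fk k}$,
$\Th_{\fk s}$.

\begin{lemma}\label{l:compact}\
\begin{enumerate}
\item If $m$ is an invariant tempered distribution on $i\fk k_0$, then
$\Lambda_m(\Th_{\fk l}\Th_{\fk k})$ has Fourier transform $A_K\wht m$.
\item If $m$ is an invariant tempered distribution on $i\fk l_0$, then
$\Lambda_m(\Th_{\fk l})$ has Fourier transform $A_L\wht m$. Its germ at
$h$ depends only on the germ of $m$ at $h$.
\item If in \textup{(2)} $m$ is a positive measure whose support contains
$h$, then the support of $\Lambda_m(\Th_{\fk l})$ contains $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $m$ has compact support. Then Lemma \ref{l:stokes} lets us
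replace the Thom forms by their Euler classes, which gives the formulas
in (1) and (2). The general case follows by multiplying $m$ by invariant
cutoffs and passing to the limit. For the statement about germs, take
$\Th_{\fk l}$ with small support.

For (3), let $m$ first be the invariant probability measure on the orbit
of a regular element $\la$. Harish-Chandra's formula for $\wht m$ shows
that $\Lambda_m(\Th_{\fk l})$ is a fixed nonzero multiple of
$\varpi_L(\la)^{-1}\sum_w\sgn(w)\delta_{w\la}$. Thus, for invariant
$\chi\in C_c^\infty(i\fk l_0)$,
$$
\langle\Lambda_m(\Th_{\fk l}),\varpi_L\chi\rangle=a\int\chi\,dm
$$
with a constant $a\ne0$. By continuity and integration this holds for all
invariant measures $m$. Since $h$ is central in $\fk l$, we may take
$\chi\ge0$ supported near $h$.
\end{proof}

\subsection{Proof of Proposition \ref{p:loc}}\

\noindent\textit{Step 1.}
On the support of $\Th_{\fk l}\Th_{\fk k}$ in $\calC$, the map
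$\eta\mapsto\eta_{\fk t}$ is proper by \eqref{eq:cone}. So Lemmas
\ref{l:stokes} and \ref{l:compact}(1) give
$$
P(\calT)=\Lambda_\calT(\Th_{\fk l}\Th_{\fk k}\,\varepsilon)
=\Lambda_\calT(\Th_{\fk l}\Th_{\fk k}\Th_{\fk s}),
$$
for any choice of the Thom forms. Take them with small supports, and
evaluate on a function supported near $h$. By compactness, only points
of $\calC$ close to the set $\Gamma$ of Lemma \ref{l:core} contribute.
Since $\Gamma\subset\Omega$, we may replace $\calT$ by $c\,\nu_\Omega$.
What remains is an integral over a neighborhood of $\Gamma$ in the
manifold $\Omega$.

\medskip
\noindent\textit{Step 2.}
Put $U=U_{\fk k}+U_{\fk s}$ and $\fk n=\fk k[\ge1]+\fk s[\ge3]$, so that
$U_\bbC=\fk n+\bar{\fk n}$. Let $h+x-\bar x\in\Gamma$. For $0\le r\le1$
put $\eta_r=h+r(x-\bar x)$, and consider the alternating form
$B(\eta_r,[Z,Z'])$ on $U_\bbC$. It vanishes on $\fk n$, because
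$[\fk n,\fk n]\subset\fk k[\ge2]+\fk s[\ge4]$. For $Z$ in $\fk k[\ge1]$
or in $\fk s[\ge3]$ we have
$$
B(\eta_r,[Z,\bar Z])=B([h,Z],\bar Z).
$$
This is negative definite on the first space and positive definite on
the second. So the Hermitian form $B(\eta_r,[Z,\bar Z'])$ on $\fk n$ is
nondegenerate. Therefore the alternating form is nondegenerate for all
$r$.

For $r=1$ this form is the matrix of Poisson brackets of the components
of $\eta\mapsto\eta_U$. Hence this map is a submersion on $\Omega$ near
$\Gamma$, and its zero set $\Sigma$ is symplectic there. The symplectic
normal bundle of $\Sigma$ is identified with $U$. Its orientation can be
computed at $r=0$. There $U$ is a symplectic subspace of the tangent
space at $h$ of the elliptic orbit through $h$. Its quadratic moment map
is $-\sum r_\al\al+\sum r_\beta\beta$, with
$\al\in\Delta(\fk k[\ge1])$ and $\beta\in\Delta(\fk s[\ge3])$. The Euler
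class is thus $\varepsilon\varpi_K/\varpi_L$, so the orientation is the
one we chose.

Now rescale $\Th_{\fk k}\Th_{\fk s}$ so that its support shrinks to
$\Sigma$. Its top component tends to integration over $\Sigma$, and its
other components tend to $0$. The group $L_0$ acts on $\Sigma$ with
moment map $\eta\mapsto\eta_{\fk l}$. Let $m_\Sigma$ be the image of the
Liouville measure of a small invariant neighborhood of $\Gamma$ in
$\Sigma$. We conclude that
\begin{equation}\label{eq:sigma}
P(\calT)=c\,\Lambda_{m_\Sigma}(\Th_{\fk l})\qquad\text{near }h.
\end{equation}

\medskip
\noindent\textit{Step 3.}
By \eqref{eq:dim}, $\dim\Sigma=2\dim_\bbC\fk s[2]$. By Lemma
\ref{l:core}, the fiber of the moment map over $h$ is the single orbit
$\Gamma$, which has half this dimension. So $\Gamma$ is Lagrangian in
$\Sigma$.

Compare $\Sigma$ with the Hermitian space $\fk s[2]$, on which $L_0$ acts
with the proper moment map $x\mapsto[x,\bar x]$. Its fiber over $h$ is
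the Lagrangian orbit $L_0\cdot e$, and $e$ has the same stabilizer as
$\xi$. By the equivariant Weinstein theorem, neighborhoods of these two
orbits are equivariantly symplectomorphic. The moment maps correspond,
since they agree on the orbits. Therefore $m_\Sigma$ agrees near $h$ with
the image $m_0$ of the Liouville measure of $\fk s[2]$.

A Gaussian integral shows that $\wht m_0(X)$ is the limit of
$\det(-\ad(X-rh)\mid\fk s[2])^{-1}$ as $r\downarrow0$. So
$A_L\wht m_0=\varpi_LS$, and $\Lambda_{m_0}(\Th_{\fk l})=P_0$ by Lemma
\ref{l:compact}(2). Together with \eqref{eq:sigma} this proves the first
assertion. The second follows from Lemma \ref{l:compact}(3). \qed

\section{Matchup between characters and regular sections}

We return to the notation of Section 2. The objects $\varpi_K$,
$\varpi_L$, $\varepsilon$, $S$, $A_K$ remain those attached to $\fk z$
in Section 5.

\subsection{Proof of Theorem \ref{t:main}}

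By Proposition \ref{p:exp} and Lemma \ref{l:hom}, near $\Omega$ we have
$\check D_k^\ga=0$ for $k<-\delta$, and
$\check D^\ga_{-\delta}=c\,\nu_\Omega$ for some constant $c$. We have to
find $c$.

Let $M$ be any finitely generated $(S(\fk s),K)$-module, supported in
$\ovl{\calO_c}\cap\fk s$, with the same $K$-structure as $\Xi$. One
choice is $M=\gr\Xi$. We expand $E\,N(M)$ at $\ga$ in two ways.

\medskip
\noindent\textit{From the character.}
Let $\Delta_K=\prod_{\al\in\Delta^+(\fk k)}(1-e^{-\al})$, and put
$$
a(X)=\frac{(\Delta_KE)(\ga\exp X)}{\varpi_K(X)\,\varepsilon(X)} .
$$
This function is smooth near $0$. The Weyl character formula gives
$$
(E\,N(M))(\ga\exp X)=a(X)\,\varepsilon(X)\,
A_K\big(\Theta_K(\ga\exp\,\cdot)\big)(X),
$$
first for finite sums of $K$-types and then by continuity. By
Proposition \ref{p:restrict}, the right side has the expansion
$a\cdot\sum_k\wht{P(\check D_k^\ga)}$. By \eqref{eq:dim}, the term with
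$k=-\delta$ has degree
$$
k_0=|\Delta^+(\fk l^\ga)|-\dim\fk s^\ga[2].
$$
By Proposition \ref{p:loc}, the distributions $P(\check D^\ga_k)$ with
$k<-\delta$ vanish near $h$. So do their derivatives, which account for
the nonconstant terms in the Taylor series of $a$. Hence the term of
degree $k_0$ in the expansion has inverse Fourier transform $a(0)\,c\,P_0$
near $h$.

\medskip
\noindent\textit{From regular sections.}
With $\mathcal B$ and $\tau$ as in Proposition \ref{p:alg}, we have
$$
\mathcal B(\ga\exp X)=b(X)\,\varpi_L(X)\,S(X),
$$
where $b$ is smooth near $0$. The term of degree $k_0$ has inverse
Fourier transform $b(0)P_0$.

\medskip
By Proposition \ref{p:alg} and Lemma \ref{l:wf}, the two answers agree
near $h$. Since $h$ is in the support of $P_0$, we get $c=b(0)/a(0)$. Let
$\fk u$ be the sum of the negative root spaces of $\fk l$. Then
$$
a(0)=\det{}'\big(1-\ga\mid\fk u+\fk k[<0]+\fk s[\ge3]\big),\qquad
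b(0)=\ch\tau(\ga)\,\frac{\det'(1-\ga\mid\fk u)}{\det'(1-\ga\mid\fk s[2])}.
$$
By \eqref{eq:res}, $T_f^*\calO\cong\fk k[<0]+\fk s[\ge2]$ as a
representation of $C$. Therefore
\begin{equation}\label{eq:final}
c=\frac{\tr(\ga\mid\psi_\calO(M))}{\det'(1-\ga\mid T^*_f\calO)} .
\end{equation}
Taking $M=\gr\Xi$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{t:bv}}

Take $\ga=1$. The measures $\nu_{\calO_\bbR}$ are tempered distributions
on $i\fk g_0$ \cite{R}, and their Fourier transforms are homogeneous of
degree $-d$. Let $u$ be $D^1_k$ for some $k<-d$, or else
$$
u=D^1_{-d}-\sum_\calO\dim\psi_\calO(\Xi)\,\wht\nu_{\calO_\bbR}.
$$
By Theorem \ref{t:main}, $\check u$ is supported on finitely many orbits
of dimension less than $2d$. If $u\ne0$, one of these orbits is open in
the support of $\check u$. This contradicts Lemma \ref{l:hom}. \qed

\subsection{Proof of Corollary \ref{c:unip}}

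The condition on the codimension makes $R(\calO,\psi)$ a finitely
generated $S(\fk s)$-module. It is supported on $\ovl\calO$, and its fiber
at $f$ is $\psi$. So \eqref{eq:final} holds for $M=R(\calO,\psi)$ as well
as for $M=\gr\Xi$, at every orbit in $\calO_c\cap\fk s$ and every
$\ga\in C_0$. A representation of $C$ is determined by its character on
$C_0$. Hence the two modules have the same isotropy representations. Now
apply Theorem \ref{t:bv}. \qed

\subsection{Examples}

\begin{example}\rm
Let $G_0=\wti{Spin}(a,b)$ with $a+b=2n$, and let $\calO_c$ have partition
$[3\ 2^{2k}\ 1^{2n-4k-3}]$ with $k>0$. Then $d=2(k+1)(n-k-1)$. Let $\Xi$
be one of the genuine representations that \cite[Section 4]{BT} matches
with a single $R(\calO,\psi)$. There $\psi$ has dimension one, so
$$
\lim_{t\downarrow0}\,t^{d}\,\Theta(\exp tX)=\wht\nu_{\calO_\bbR}(X).
$$
Representations attached to the same orbit have the same limit. Their
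characters $\psi|_C$ are read off from the expansions at the other
elements of $C_0$.
\end{example}

\begin{example}\rm
Let $G_0$ be the double cover of $SL(3,\bbR)$, so that $K=SL(2,\bbC)$.
Let $\Xi$ be the genuine representation attached to the minimal orbit
\cite{To}. Its $K$-types have dimensions $2,6,10,\dots$. Here
$\calO=(\bbC^2\setminus0)/C$, the group $C$ is cyclic of order four, and
$\Xi|_K=R(\calO,\psi)$ for a faithful character $\psi$.

Let $\ga$ generate $C$. Then $\fk z_0\cong\fk{gl}(2,\bbR)$, and $\ga$ has
eigenvalues $1,-1$ on $T_f^*\calO$. The two half cones $\Omega_\pm$ in
$i\fk z_0$ come from the triples $\{e,h,f\}$ and $\{f,-h,e\}$. On the
corresponding isotropy representations $\ga$ acts by $i$ and $-i$, in
some order. With a suitable labeling,
$$
\Theta(\ga\exp tX)=\frac{i}{2t}
\big(\wht\nu_{\Omega_+}-\wht\nu_{\Omega_-}\big)(X)+O(1).
$$
\end{example}

\begin{thebibliography}{BGV}

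\bibitem[AV]{AV} J. Adams, D. Vogan, \emph{Associated varieties for real
reductive groups}, Pure Appl. Math. Q. 17 (2021).

\bibitem[BT]{BT} D. Barbasch, W.-Y. Tsai, \emph{Representations
associated to small nilpotent orbits for real Spin groups}, J. Lie Theory
28 (2018).

\bibitem[BV]{BV} D. Barbasch, D. Vogan, \emph{The local structure of
characters}, J. Funct. Anal. 37 (1980).

\bibitem[BGV]{BGV} N. Berline, E. Getzler, M. Vergne, \emph{Heat kernels
and Dirac operators}, Springer, 1992.

\bibitem[Br]{Br} J.-L. Brylinski, \emph{A differential complex for
Poisson manifolds}, J. Differential Geom. 28 (1988).

\bibitem[Ch]{Ch} J.-T. Chang, \emph{Asymptotics and characteristic cycles
for representations of complex groups}, Compositio Math. 88 (1993).

\bibitem[DM]{DM} D. Davis, L. Mason-Brown, \emph{Hodge theory,
intertwining functors, and the Orbit Method for real reductive groups},
arXiv:2503.14794.

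\bibitem[DHV]{DHV} M. Duflo, G. Heckman, M. Vergne, \emph{Projection
d'orbites, formule de Kirillov et formule de Blattner}, M\'em. Soc. Math.
France 15 (1984).

\bibitem[HC1]{HC1} Harish-Chandra, \emph{Invariant eigendistributions on
a semisimple Lie algebra}, Publ. Math. IH\'ES 27 (1965).

\bibitem[HC2]{HC2} Harish-Chandra, \emph{Invariant eigendistributions on
a semisimple Lie group}, Trans. Amer. Math. Soc. 119 (1965).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial
differential operators I}, Springer, 1983.

\bibitem[Ki]{Ki} F. Kirwan, \emph{Cohomology of quotients in symplectic
and algebraic geometry}, Princeton Univ. Press, 1984.

\bibitem[Ne]{Ne} L. Ness, \emph{A stratification of the null cone via the
moment map}, Amer. J. Math. 106 (1984).

\bibitem[R]{R} R. Ranga Rao, \emph{Orbital integrals in reductive
groups}, Ann. of Math. 96 (1972).

\bibitem[SV]{SV} W. Schmid, K. Vilonen, \emph{Characteristic cycles and
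wave front cycles of representations of reductive Lie groups}, Ann. of
Math. 151 (2000).

\bibitem[Se]{Se} J. Sekiguchi, \emph{Remarks on real nilpotent orbits of
a symmetric pair}, J. Math. Soc. Japan 39 (1987).

\bibitem[To]{To} P. Torasso, \emph{Quantification g\'eom\'etrique,
op\'erateurs d'entrelacement et repr\'esentations unitaires de
$\wti{SL}_3(\bbR)$}, Acta Math. 150 (1983).

\bibitem[Ve]{Ve} M. Vergne, \emph{Quantization of algebraic cones and
Vogan's conjecture}, Pacific J. Math. 182 (1998).

\bibitem[V]{V} D. Vogan, \emph{Associated varieties and unipotent
representations}, in Harmonic analysis on reductive groups, Progr. Math.
101, Birkh\"auser, 1991.

\end{thebibliography}

\end{document}
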